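# The smallest cusped hyperbolic orbifolds in dimensions 10, 11, 12, 13 and 17

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belolipetsky and Emery determined the smallest non-compact *arithmetic* hyperbolic $n$-orbifolds. Without arithmeticity the minimum was known for $n\le 9$. We remove the arithmeticity and orientability hypotheses for $n=10,11,12,13,17$. We deduce that the orbifold of the lattice $\mathrm{II}_{17,1}$ is the smallest non-compact hyperbolic orbifold of dimension at most $17$.

## 1. Introduction

For a lattice $\Gamma<\operatorname{Isom}(\mathbb H^n)$, write $\operatorname{vol}\Gamma$ for the volume of $\mathbb H^n/\Gamma$. For any group $K$ of isometries, $K^+$ is its orientation-preserving subgroup.

### Previous results

**Theorem A** (Belolipetsky–Emery [BE] for odd $n$; Belolipetsky [B1] for even $n$; see [B2, §3]). *For $n\ge4$ there is a unique orientable non-compact arithmetic hyperbolic $n$-orbifold of smallest volume $\omega_n$. With $P_j=\prod_{i\le j}(2i-1)!\,\zeta(2i)/(2\pi)^{2i}$,*
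$$\omega_{10}=\frac{4(2\pi)^5}{9!!}P_5,\qquad \omega_{11}=\frac{3^{11/2}}{32}L(6,\chi_{-3})P_5,\qquad \omega_{12}=\frac{126(2\pi)^6}{11!!}P_6,$$
$$\omega_{13}=\frac{2667}{64}\zeta(7)P_6,\qquad \omega_{17}=\frac{\zeta(9)}{128}P_8 .$$

Emery [E] showed that for $n\equiv1\pmod 8$ the minimizer comes from $\mathrm{II}_{n,1}$.

The minimal volume conjecture [B2, §5] predicts that "arithmetic" can be deleted from Theorem A. The smallest non-compact orbifolds were found by Siegel [S] for $n=2$, Meyerhoff [M] for $n=3$, Hild–Kellerhals [HK] for $n=4$, and Hild [Hi] for $5\le n\le9$. To my knowledge no case with $n\ge10$ was known.

### New results

For $n=10,11,12,13,17$, let $M_n$ be the root lattice $A_1,A_2,A_3,D_4,E_8$ respectively. Let $\Gamma_n$ be the group of automorphisms of
$$N_n=\mathrm{II}_{1,1}\oplus E_8\oplus M_n$$
that preserve the positive cone.

**Theorem 1.** *Let $n\in\{10,11,12,13,17\}$, and let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be any non-uniform lattice, arithmetic or not.*

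1. *If $\Gamma$ preserves orientation, then $\operatorname{vol}\Gamma\ge\omega_n$, with equality if and only if $\Gamma$ is conjugate to $\Gamma_n^+$.*
2. *In general $\operatorname{vol}\Gamma\ge\omega_n/2$, with equality if and only if $\Gamma$ is conjugate to $\Gamma_n$.*

**Corollary 2.** *Among all non-compact hyperbolic orbifolds of dimension $2\le n\le17$, the unique smallest is $\mathbb H^{17}/\Gamma_{17}$. Its volume is*
$$\frac{691\cdot3617\;\zeta(9)}{2^{39}\,3^{10}\,5^4\,7^2\cdot11\cdot13\cdot17}\approx1.036\cdot10^{-18}.$$

We do not treat compact orbifolds, and we do not determine the minimum in the remaining dimensions.

As in [M, HK, Hi], we start from the horoball density bound, which forces every cusp to have a very large point group. We then produce a cusp containing the rotation subgroup of the affine Weyl group of $E_8$. Averaging over the Ford domain at that cusp determines its translation lattice, and this determines $\Gamma$. The device in Lemma 7, producing new horoballs until two overlap, goes back to Adams [Ad] in dimension 3.

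## 2. Quoted facts

"Norm" means squared length. Root systems are simply laced with roots of norm 2, and $A_k,D_k,E_k$ also denote the root lattices. $B_k$ is the signed permutation group, of order $2^kk!$.

**(F1)** (Böröczky [Bö]; see [K].) If the $\Gamma$-translates of a horoball at a cusp are disjoint, their image in $\mathbb H^n/\Gamma$ has volume at most $d_n\operatorname{vol}\Gamma$, where
$$d_n=\frac{(n+1)\sqrt n}{(n-1)\,(n-1)!\;2^{(n-1)/2}\,v_n}$$
and $v_n$ is the volume of the regular ideal simplex.

**(F2)** A periodic subset of $\mathbb R^m$ with minimal distance at least $\sqrt2$ has volume per point at least $\rho_m$. Here $\rho_8=1$ [V]. By Rogers' bound [CS, Table 1.2] we may take $\rho_m\ge0.15$ for all $m\le 13$, and
$$\rho_9,\dots,\rho_{16}=0.73,\ 0.52,\ 0.36,\ 0.238,\ 0.15,\ 0.094,\ 0.056,\ 0.033 .$$
Sphere packings in dimensions $1,2,3,4$ have density at most $1,\ 0.907,\ 0.7405,\ 0.648$ [CS, Ha]. A lattice of rank $j\le8$ and minimal norm at least 2 has covolume at least $\kappa_j$ [CS], where
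$$\kappa_0,\dots,\kappa_8=1,\sqrt2,\sqrt3,2,2,2,\sqrt3,\sqrt2,1 .$$

**(F3)** (Plesken [P], Nebe–Plesken [NP].) A maximal finite subgroup of $\mathrm{GL}_m(\mathbb Q)$ is a block product of groups $P\wr S_a$, with pairwise non-conjugate primitive irreducible maximal finite groups $P$. By the tables there, such a $P$ of degree $d\le16$ satisfies one of the following:

- $P=\operatorname{Aut}R$ with $R=A_d$ $(d\ne3,7)$, $D_4$, $E_6$, $E_7$ or $E_8$;
- $d\ge6$ and $|P|\le d!$.

The largest order $o_j$ of a finite subgroup of $\mathrm{GL}_j(\mathbb Q)$ is given by
$$o_0,\dots,o_7=1,\ 2,\ 12,\ 48,\ 1152,\ 3840,\ 103680,\ 2903040 .$$
A lattice of rank 4 with more than 288 automorphisms is similar to $\mathbb Z^4$ or $D_4$ [D].

**(F4)** The group $W(E_8)^+$ is quasisimple of order $348364800$ and has no proper subgroup of index below 120. The groups $W(E_6)^+$ and $W(E_7)^+$ have none of index below 27 [At]. For $k\ge5$, $\mathrm{Alt}_k$ has none of index below $k$.

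Let $k\ge10$ and $r\le k/2$. A subgroup of $\mathrm{Alt}_k$ whose index is less than $\binom kr$, and is not $\frac12\binom k{k/2}$, stabilizes a set $J$ with $|J|>k-r$ and contains $\mathrm{Alt}(J)$ [DM, Theorem 5.2A].

**(F5)** [CS, Chapters 4, 21.] The squared covering radii of $A_1,A_2,A_3,D_4,E_8$ are $\frac12,\frac23,1,1,1$. The points of $E_8$ nearest to a deep hole $x$ are $x\pm e_i$ for an orthonormal basis $(e_i)$. The mean of $\operatorname{dist}(x,E_8)^2$ is $929/1620$. On the fundamental alcove, $\operatorname{dist}(x,E_8)=|x|$.

## 3. Cusps

Put $m=n-1$ and $E=\mathbb R^m$. Write $\mathbb R^{n,1}=\mathbb R\delta\oplus\mathbb R\delta'\oplus E$, where $\delta,\delta'$ are null, orthogonal to $E$, and $(\delta,\delta')=-1$. For $z\in E$ put $\nu(z)=\delta'+z+\frac12|z|^2\delta$, so that $(\nu(z),\nu(w))=-\frac12|z-w|^2$. The point $(z,t)$ of the upper half-space is $p=(\nu(z)+\frac12t^2\delta)/t$, and
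$$-(p,\delta)=\frac1t,\qquad -(p,c\nu(w))=\frac{c\,(|z-w|^2+t^2)}{2t}.\tag{1}$$

Let $\Gamma$ be an orientation-preserving non-uniform lattice. Place any chosen cusp at $\delta$, and put $\Omega=\Gamma\delta$. Scale $\delta$ so that the horoballs $\{p:-(p,v)<1/\sqrt2\}$, $v\in\Omega$, are disjoint and two of them are tangent. Then
$$C=\{-(v,v'):v\ne v'\text{ in }\Omega\}$$
is a closed discrete subset of $[1,\infty)$ containing 1.

Each $v\in\Omega\setminus\{\delta\}$ equals $c\nu(w)$ for a *level* $c\in C$ and a *centre* $w\in E$. Distinct vectors have distinct centres. If $r_\gamma$ is the reflection in a vector $\gamma$ of norm 2, then $-(v,r_\gamma v)=(v,\gamma)^2$. Hence
$$v,\ r_\gamma v\in\Omega\quad\Longrightarrow\quad (v,\gamma)^2\in\{0\}\cup C .\tag{2}$$

The stabilizer $\Lambda$ of the cusp fixes $\delta$ and is a crystallographic group on $E$. Let $L$ be its translation lattice and $F\subset\mathrm{SO}(E)$ its point group. Put
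$$\mu=|F|/\operatorname{covol}L=1/\operatorname{vol}(E/\Lambda).$$
Let $X$ be the set of centres of level 1, and choose the origin in $X$. Then $L\subset X$, and $X$ has minimal distance at least $\sqrt2$. Let $H\subset F$ be the stabilizer of the origin in $\Lambda$. The orbit $\Lambda\cdot0$ has volume per point $|H|/\mu$, so $|H|\ge\rho_m\mu$.

**Lemma 3.** $\operatorname{vol}\Gamma\ge e/(n(n+1)\mu)$.

*Proof.* In the Klein model the volume density is $(1-|x|^2)^{-(n+1)/2}$. The regular ideal simplex has Euclidean volume $\sqrt n(1+1/n)^{(n+1)/2}/n!$, and $|x|^2$ has mean $1/(n+2)$ on it. Jensen's inequality gives
$$v_n\ge\frac{\sqrt n}{n!}\Big(1+\frac2n\Big)^{(n+1)/2}\ge \frac{e\sqrt n}{n!}.$$
The cusp $\{t>\sqrt2\}/\Lambda$ has volume $1/(m2^{m/2}\mu)$. Apply (F1). ∎

Call a continuous $\Lambda$-invariant function $f>0$ on $E$ a *majorant* if $f(z)\ge2/c-|z-w|^2$ for all $z\in E$ and $c\nu(w)\in\Omega$.

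**Lemma 4.** *If $f$ is a majorant and $K$ is the mean of $f^{-m/2}$, then $\operatorname{vol}\Gamma\ge K/(m\mu)$.*

*Proof.* By (1), on the region $\{t^2>f(z)\}$ the vector $\delta$ is the unique minimizer of $-(p,\cdot)$ on $\Omega$. So this region, modulo $\Lambda$, embeds in $\mathbb H^n/\Gamma$. Integrate $t^{-m-1}\,dt\,dz$. ∎

## 4. Root systems in a cusp

Let $R\subset E$ be an irreducible root system of rank $k$, with span $U$, root lattice $\mathbb ZR$ and dual lattice $R^*$. Its Weyl group acts trivially on $U'=U^\perp$.

**Lemma 5.** *If $k\ge6$ and $W(R)^+\subset F$, there is $\ell\ge1$ such that $\ell\mathbb ZR\subset L$ and the projection of $L$ to $U$ lies in $\ell R^*$. Hence, when $m-k\le8$,*
$$\operatorname{covol}L\ge\ell^k\kappa_{m-k}/\sqrt{\det R}.$$
*Moreover, the group $W(R)^+$ determines $R$.*

*Proof.* Let $\mathfrak a$ be the $\mathbb Z$-span of the operators $g-1$, $g\in W(R)^+$. Put $p_\alpha(z)=(z,\alpha)\alpha$. If $\alpha\perp\beta$, then $p_\alpha+p_\beta=1-r_\alpha r_\beta\in\mathfrak a$. If $(\alpha,\beta)=-1$, then
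$$p_\alpha+p_\beta+p_{\alpha+\beta}=2-r_\alpha r_\beta-r_\beta r_\alpha\in\mathfrak a.$$
Each root $\gamma$ is orthogonal to a subsystem $A_1^2$ and to a subsystem $A_2$. So $2p_\gamma$ and $3p_\gamma$ lie in $\mathfrak a$, and hence so does $p_\gamma$.

Thus $(L,\gamma)\gamma\subset L$. Therefore $(L,\gamma)=\ell\mathbb Z$ with $\ell\ge1$, and $\ell$ is independent of $\gamma$ by transitivity. This proves the inclusions. The covolume of $L$ is that of its projection to $U$ times that of $L\cap U'$, which gives the inequality. Finally, $\mathfrak aL=\ell\mathbb ZR$, and the shortest vectors of this lattice form $\ell R$. ∎

For the rest of this section let $k\ge8$. Let $\widetilde W$ be the affine Weyl group of *scale* $\ell$ with mirrors $(z-z_0,\alpha)\in\ell\mathbb Z$, $\alpha\in R$, and assume $\widetilde W^+\subset\Lambda$. A point $w$ is *special* if $(w-z_0,\alpha)\in\ell\mathbb Z$ for all $\alpha\in R$.

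Given $v=c\nu(w)\in\Omega$, choose an alcove containing $w$. Its walls have outward normals $\gamma_0,\dots,\gamma_k\in\mathbb R^{n,1}$ of norm 2, with reflections $r_i$. Put $t_i=-(v,\gamma_i)\ge0$. If $a_i$ are the marks of the affine diagram, then
$$\sum a_it_i=c\ell.\tag{3}$$

**Lemma 6.** *If $c\ell<4$, then some $t_i$ vanishes, $\widetilde Wv\subset\Omega$, and every nonzero $t_i$ is at least 1. If $c\ell<2$, then $w$ is special.*

*Proof.* Suppose all $t_i>0$. The two smallest satisfy $t_i+t_j\le2c\ell/9<1$. Then
$$-(v,r_ir_jv)=t_i^2+t_j^2-t_it_j(\gamma_i,\gamma_j)$$
lies in $(0,1)$, which is impossible. So a reflection of $\widetilde W$ fixes $v$, and $\widetilde Wv=\widetilde W^+v$. Now apply (2). If $c\ell<2$, then (3) shows that exactly one $t_i$ is nonzero, and its mark is 1. ∎

Write $v=c\nu(w)=g\delta$ with $g\in\Gamma$. Then $g^{-1}\delta=c\nu(w')$ has the same level. Let $\sigma$ be the reflection in $\beta=(v-\delta)/\sqrt c$. It exchanges $v$ and $\delta$, and commutes with every isometry fixing both.

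So $T=\sigma g$ is a Euclidean isometry of $E$ with $Tw'=w$, and it conjugates the stabilizer $\Lambda_{w'}$ to $\Lambda_w$. Let $A$ be its linear part.

Call $v$ *reflective* for $\widetilde W$ if $w$ is special and $\sigma\widetilde W^+\sigma\subset\Gamma$. This holds if $w$ and $w'$ are special and $A$ normalizes $W(R)^+$. Indeed, $T$ then normalizes $\widetilde W$, so $\sigma\widetilde W^+\sigma=g\widetilde W^+g^{-1}$.

Put $\varphi=(1+\sqrt5)/2$.

**Lemma 7.** *Let $v$ be reflective of level $c$.*

1. *If $c=1$ and $\ell<\varphi$, then $\ell\in\{1,\sqrt2\}$.*
2. *If $\ell=1$, then $c\notin(1,2)$.*
3. *If $c=\ell=1$, then $\sigma r\in\Gamma$ for every reflection $r\in\widetilde W$.*

*Proof.* Let $r\in\widetilde W$ be a reflection fixing $v$. The subgroup $\Gamma'=\langle\widetilde W^+,\sigma\widetilde W^+\sigma\rangle$ of $\Gamma$ is normalized by the commuting involutions $r$ and $\sigma$. So $\langle\widetilde W,\sigma\rangle=\Gamma'\langle r,\sigma\rangle$, and this group maps $\delta$ into $\Omega$.

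Let $\gamma$ be a normal of norm 2 to a mirror $(z-w,\alpha)=\ell$, with sign chosen so that $(\beta,\gamma)=-x$, where $x=\ell\sqrt c$. The group $\langle\sigma,r_\gamma\rangle$ contains the reflections in the norm 2 vectors
$$(x^2-1)\beta+x\gamma\quad\text{and}\quad(x^3-2x)\beta+(x^2-1)\gamma.$$
By (2) applied to $\delta$, neither $c(x^2-1)^2$ nor $cx^2(x^2-2)^2$ lies in $(0,1)$. This gives parts 1 and 2.

In part 3, $\sigma r_\gamma$ has order 3. It therefore lies in $\Gamma'$, which is normal of index dividing 4 in $\langle\widetilde W,\sigma\rangle$. ∎

## 5. The point group

From now on, assume $n\in\{10,11,12,13,17\}$ and $\operatorname{vol}\Gamma\le\omega_n$. By Lemma 3, every cusp satisfies $\mu>\mu_n$ and $2|H|>\tau_n$, with the following values.

| $n$ | 10 | 11 | 12 | 13 | 17 |
|---|---|---|---|---|---|
| $\omega_n<$ | $1.13\cdot10^{-10}$ | $3.53\cdot10^{-11}$ | $2.14\cdot10^{-11}$ | $1.21\cdot10^{-12}$ | $2.08\cdot10^{-18}$ |
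| $\mu_n$ | $2.18\cdot10^8$ | $5.8\cdot10^8$ | $8.1\cdot10^8$ | $1.23\cdot10^{10}$ | $4.27\cdot10^{15}$ |
| $\tau_n$ | $3\cdot10^8$ | $6\cdot10^8$ | $5.8\cdot10^8$ | $5.8\cdot10^9$ | $2.8\cdot10^{14}$ |

Call $R$ *large* if it is $A_m$ with $m\ge11$, or $D_k$, or $E_8$, and its rank satisfies $k\ge8$ and $k>m/2$. If $R$ is large and $W(R)^+$ is normal in $F$, Lemma 5 gives
$$\mu\le\frac{|\operatorname{Aut}R|\,\sqrt{\det R}\;o_{m-k}}{2\,\kappa_{m-k}\,\ell^k}.\tag{4}$$
At $\ell=\sqrt2$ the right side is less than $\mu_n$, with four exceptions:

| $(R,m)$ | $(D_{11},11)$ | $(D_{12},12)$ | $(D_{16},16)$ | $(E_8,12)$ |
|---|---|---|---|---|
| bound (4) at $\ell=\sqrt2$ | $<1.81\cdot10^9$ | $<3.07\cdot10^{10}$ | $<5.36\cdot10^{15}$ | $<1.26\cdot10^{10}$ |

Since $(\sqrt2/\varphi)^8<0.35$, we always have $\ell<\varphi$.

**Proposition 8.** *Every cusp is of one of the following types.*

- *(I) $H$ contains $W(R)^+$ for a large $R$, and this subgroup is normal in $F$.*
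- *(II) $m=16$, $H\supset W(E_8)^+\times W(E_8)^+$, and $X=L=\ell_1E_8\oplus\ell_2E_8$ with $\ell_1\ell_2<2$.*

*Proof.* Let $G\supset F$ be a maximal finite subgroup of $\mathrm{GL}(L\otimes\mathbb Q)$. Since $|H|>m!$, some factor of $G$ in (F3) comes from a root system. So $G$ contains a reflection, and
$$I:=[G^+:H]<|G|/\tau_n.$$

Consider products in (F3) with no factor $B_k$ and no factor built from $E_8$. None exists in dimension 1 or 3. In dimensions $2,4,5,\dots,16$ their orders are at most
$$12,\ 1152,\ 1440,\ 103680,\ 2903040,\ 2654208,\ 3.5\cdot10^7,\ 1.2\cdot10^8,$$
$$3.4\cdot10^9,\ 2.2\cdot10^{10},\ 3.1\cdot10^{11},\ 1.7\cdot10^{13},\ 4.2\cdot10^{13},\ 7.2\cdot10^{14}.$$
Multiplying out the orders, the condition $|G|>\tau_n$ leaves these cases.

- (a) $G=\operatorname{Aut}A_m$, with $m\ge11$ and $I\le2$.
- (b) $G$ has a factor $B_k$ as in the table below.
- (c) $m\in\{11,12\}$ and $G$ has a factor $W(E_7)$, with $I\le5$; or $G=\operatorname{Aut}(E_6)\wr S_2$, with $I\le3$; or $G$ is $B_7\times\operatorname{Aut}D_4$ or $\operatorname{Aut}(D_4)\wr S_3$, with $I=1$.
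- (d) $G=W(E_8)\times G'$.
- (e) $G=W(E_8)\wr S_2$.

| $m$ | 10 | 11 | 11 | 12 | 12 | 12 | 16 | 16 | 16 | 16 | 16 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $k$ | 10 | 11 | 9 | 12 | 10 | 8 | 16 | 14 | 12 | 10 | 9 |
| $I\le$ | 6 | 140 | 3 | 338 | 7 | 2 | 4897 | 61 | 8 | 1 | 1 |

The group $G$ need not preserve the metric of $E$. However, each subgroup $W(R)^+\subset F$ found below is absolutely irreducible on the span of $R$ and trivial on a complement. So, after rescaling, $R$ is a root system for that metric.

**Case (a).** Here $H\supset\mathrm{Alt}_{m+1}=W(A_m)^+$, which gives type (I).

**Case (b).** Let $S$ be $H$ or $F$. The group $N=S\cap W(D_k)^+$ is normal in $S$. It has index at most $I$ in $W(D_k)^+=Z\rtimes\mathrm{Alt}_k$, where $Z$ is the group of even sign changes.

By (F4), the image of $N$ in $\mathrm{Alt}_k$ stabilizes a set $J$ and contains $\mathrm{Alt}(J)$, where $|J|\ge8$ and $|J|>m/2$. For the entries $140,338,4897,61$ take $r=3,4,6,2$. For the other entries $|J|=k$.

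Put $s=k-|J|$. Then
$$[Z:N\cap Z]\le I\Big/\binom ks<2^{k-2-s}.$$
So $N$ meets the group $Z_J$ of even sign changes on $J$ in an $\mathrm{Alt}(J)$-invariant subgroup of order greater than 2. Hence $N\supset Z_J$. Since $\mathrm{Alt}(J)$ is perfect and acts trivially on $Z/Z_J$, taking commutators gives $N\supset W(D_J)^+$. This subgroup is normal in $S$, because $J$ is the unique largest orbit of $N$.

We obtain sets $J_H\subset J_F$. Take $R=D_{J_F}$; by (4) its scale satisfies $\ell<2$. The group $\Lambda$ contains $\ell D_{J_H}\rtimes W(D_{J_H})^+$ and all its $\Lambda$-conjugates. By Lemma 6 the origin is special for each of them. So $H$ contains the normal closure of $W(D_{J_H})^+$ in $F$, which is $W(R)^+$. This gives type (I).

**Case (c).** We show that $\mu<\mu_n$, a contradiction. The group $\operatorname{Aut}(D_4)^+$ contains an element $g$ with $g^2-g+1=0$ on the span of $D_4$. Extend $g$ by the identity. Then $g(1-g)$ is the projection onto that span. So if $g\in F$, the lattice $L$ splits and
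$$\mu\le|G|/(2\kappa_4\kappa_{m-4}).\tag{5}$$
This excludes the two groups with $I=1$.

For $\operatorname{Aut}(E_6)\wr S_2$ we have $H\supset W(E_6)^+$. Lemma 5 gives $\operatorname{covol}L\ge1$, so $\mu\le|G|/2<1.1\cdot10^{10}$.

If $G$ has a factor $W(E_7)$, then $H\supset W(E_7)^+$ and $\operatorname{covol}L\ge\sqrt2$. For $m=12$ this gives $\mu<4\cdot10^9$. For $m=11$ it gives $|F|>1.14\cdot10^9$, which forces $G=W(E_7)\times\operatorname{Aut}D_4$ and $F=G^+$. Then (5) gives $\mu<6\cdot10^8$.

**Case (d).** If $m=16$, then $|G'|\le|B_8|$ and $I\le25$. So $H\supset W(E_8)^+$, and Lemma 5 gives $\mu\le|G|/2<3.6\cdot10^{15}$, a contradiction.

If $m\le12$, it suffices to show $H\supset W(E_8)^+$. For $m\le11$ this follows from $I\le57$.

Let $m=12$, so that $I\le138$, and suppose $H\not\supset W(E_8)^+$. Then $I\ge120$, and $H\cap W(E_8)^+$ is not normal in $W(E_8)^+$. So the projection of $H$ to $W(E_8)$ does not contain $W(E_8)^+$, and has order at most $|W(E_8)|/120$. Therefore $|H\cap G'|>499$, which forces $H\cap G'=\operatorname{Aut}(D_4)^+$.

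This subgroup is normal in $F$. So every $w\in\Lambda\cdot0$ is fixed by an element of $\Lambda$ with linear part $g$, where $g$ is as in case (c). Hence $g(1-g)w\in L$. Thus the orbit projects into the rank 4 lattice $L\cap U'$, and its fibres are packings in $\mathbb R^8$. It follows that $|H|/\mu\ge\kappa_4\rho_8=2$. This gives $I<17$, a contradiction.

**Case (e).** Call the two Weyl groups $W_1,W_2$. Here $I\le3467<120^2$, so $H\cap(W_1^+\times W_2^+)$ projects onto one factor, say $W_1^+$. Then $H\cap W_1^+$ is normal in $W_1^+$, of index at most $3467$. Hence $H\supset W_1^+$.

Lemma 5 gives $\ell_1^8\le|G|/(2\mu)<114$, so $\ell_1<2$. By Lemma 6, $X$ projects into $\ell_1E_8$. Hence $|H|/\mu\ge\rho_8=1$ and $I<114$, so $H\supset W_2^+$ too.

Now $L=\ell_1E_8\oplus\ell_2E_8$ with $(\ell_1\ell_2)^8<114$, and $X=L$ by Lemma 6. This is type (II). ∎

## 6. Finding an $E_8$ cusp

**Proposition 9.** *At a cusp of type (I), $\ell=1$, all vectors of level 1 are reflective, and no level lies in $(1,2)$.*

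*Proof.* We have $\widetilde W^+=\ell\mathbb ZR\rtimes W(R)^+\subset\Lambda$. Let $v$ have level $c$ with $c\ell<2$. Then $w$ and $w'$ are special.

The group $AW(R)^+A^{-1}$ lies in $F$, so it preserves $U$. It acts irreducibly on $AU$, and $AU\cap U\ne0$. Hence $AU=U$. Being a perfect subgroup of $\operatorname{Aut}R$, it equals $W(R)^+$. So $v$ is reflective. By Lemma 7, it remains to exclude $\ell=\sqrt2$ in the four exceptions listed after (4).

Suppose $\ell=\sqrt2$. We claim that every vector of level less than 2 has special centre. If not, take a counterexample $v$ of least level $c$. By (3) and Lemma 6, the marks of the nodes with $t_i\neq0$ sum to 2. So some node $i_1$ has $t:=t_{i_1}\in[1,c/\sqrt2]$, and then $t^2<c$.

The affine diagram contains a path $i_1,\dots,i_p$ with $t_{i_2}=\dots=t_{i_p}=0$, where $p=3$ for $D_m$ and $p=6$ for $E_8$. The vectors
$$v+t(\gamma_{i_1}+\dots+\gamma_{i_j}),\qquad0\le j\le p,$$
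lie in $\widetilde Wv\subset\Omega$ and have pairwise products $-t^2$. Move one of them to $\delta$ by $\Gamma$. The other $p$ then have level $t^2<c$, so their centres are special. These centres are pairwise at squared distance $2/t^2\le2$.

For $D_m$ this is impossible, since the only nonzero vectors of norm at most 2 in $\sqrt2D_m^*$ are $\pm\sqrt2e_i$. For $E_8$ the six centres have equal projections to $\sqrt2E_8$. They would then be six equidistant points in $\mathbb R^4$, which is also impossible. This proves the claim.

Let $\Sigma$ be the set of special points. By the claim, $f=\max(1,\,2-\operatorname{dist}(z,\Sigma)^2)$ is a majorant. It equals 1 outside a set of density at most $V_k/\operatorname{covol}(\sqrt2R^*)<0.26$, where $V_k$ is the volume of the unit $k$-ball. Lemma 4 gives $\operatorname{vol}\Gamma\ge0.74/(m\mu)$. This exceeds $\omega_n$ in all four cases. ∎

**Proposition 10.** *At a cusp of type (II), $X=L=E_8\oplus E_8$, and all vectors of level 1 are reflective for the first factor.*

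*Proof.* Let $R_i,W_i,\widetilde W_i$ belong to the two factors, with $\ell_1\le\ell_2$. A subgroup of $F$ conjugate to $W_1^+$ in $\mathrm O(E)$ is perfect, so it preserves both summands. It is therefore $W_1^+$ or $W_2^+$.

Take $v=\delta'$. Then $w=0$, $w'\in L$, and $AR_j=R_1$ for some $j$. Let $\alpha\in R_1$. Since $g=\sigma T$, the group $\Gamma$ contains the $\sigma$-conjugate of the translation by $\ell_j\alpha$. So $\sigma\nu(\ell_j\alpha)\in\Omega$, and
$$-\big(\sigma\nu(\ell_j\alpha),\nu(\ell_1\alpha)\big)=(\ell_1\ell_j-1)^2<1.$$
Hence $\ell_1=\ell_j=1$, and $T$ conjugates $\widetilde W_j$ to $\widetilde W_1$. So $\delta'$ and its $L$-translates are reflective for $\widetilde W_1$.

Suppose $\ell_2>1$. Then $j=1$, so $\delta'$ is also reflective for $\widetilde W_2$. Lemma 7 gives $\ell_2\ge\sqrt2$.

If some vector had level in $(1,2)$, its points $w,w'$ would be special for $\widetilde W_1$. By Lemma 7(2), its map $A$ would conjugate $W_1^+$ to $W_2^+$. Then $(1-h)w\in L$ for all $h\in W_1^+\times W_2^+$. Taking $h$ with $h^2-h+1=0$ gives $w\in L=X$, which is impossible.

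So $\max(1,\,2-\operatorname{dist}(z,L)^2)$ is a majorant, with $K\ge1-V_{16}/16>0.98$. Since $F$ cannot exchange the summands, $\mu\le|W(E_8)|^2/32$. Lemma 4 gives $\operatorname{vol}\Gamma>4\cdot10^{-18}$, a contradiction. ∎

**Proposition 11.** *Some cusp is of type (II), or of type (I) with $R=E_8$.*

*Proof.* Take a cusp of type (I) with $R=A_m$ or $D_k$, and let $\sigma$ be the reflection attached to $\delta'$. By Proposition 9 and Lemma 7(3), $\langle\widetilde W,\sigma\rangle^+\subset\Gamma$.

The diagram formed by $\sigma$ and the walls of an alcove at the origin is the affine diagram of $R$, with one extra node joined to the affine node. It contains $\widetilde E_8$, the tree with arms of lengths $1,2,5$. For $A_m$, branch at the affine node. For $D_k$, branch at its neighbour in the affine diagram.

So $\Gamma$ has a cusp whose point group contains $W(E_8)^+$, acting irreducibly on an 8-dimensional subspace. Suppose this cusp had type (I) with a system $R'$ of type $A$ or $D$. The group $\operatorname{Aut}R'$ maps to $S_{17}$ with solvable kernel. By (F4), $W(E_8)^+$ would then act trivially on the span of $R'$. That span has codimension less than 8, a contradiction. ∎

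Fix a cusp as in Proposition 11. Write points of $E$ as $z=(x,y)\in U\oplus U'$, where $U$ is the span of the (first) $E_8$. By Lemmas 5 and 6,
$$L=E_8\oplus M,\qquad X=E_8\times Y,\qquad M\subset Y\subset U'.$$
For $w\in X$, let $\sigma_w$ be the reflection in $\beta_w=\nu(w)-\delta$. We have
$$(c\nu(z),\beta_w)=c\big(1-\tfrac12|z-w|^2\big).\tag{6}$$
Let $\mathcal W$ be generated by $\widetilde W$ and all the $\sigma_w$. By Lemma 7(3), $\mathcal W^+\subset\Gamma$. So $\mathcal Wv\subset\Omega$ whenever $v\in\Omega$ is fixed by a reflection of $\mathcal W$.

Apply (2) to $\delta$ and the vector $\sigma_w\beta_0$, for $w\ne0$. We find that $(\frac12|w|^2-1)^2\notin(0,1)$. Hence
$$\text{every nonzero vector of }M\text{ has norm }2\text{ or at least }4.\tag{7}$$

**Lemma 12.** *No $v\in\Omega$ has centre $z=(x,y)$ with $x$ a deep hole of $E_8$ and $|y-y_0|=1$ for some $y_0\in Y$.*

*Proof.* Put $e_9=y_0-y$. The 16 points $w=(x\pm e_i,y_0)$ lie in $X$, and by (6) the $\sigma_w$ fix $v$. They act on $v^\perp/\mathbb Rv\cong E$ as the reflections in $w-z=e_9\pm e_i$, which generate $W(D_9)$.

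So the point group at $v$, which is conjugate to $F$, contains the perfect group $W(D_9)^+$ with a 9-dimensional irreducible constituent. But a subgroup of index at most 2 in $F$ preserves $U$ and $U'$, and both have dimension at most 8. ∎

## 7. The translation lattice

**Proposition 13.** $Y=M\cong M_n$.

*Proof.* For $n=17$ this is Proposition 10. So let $d=\dim U'=n-9\le4$. If $M$ has covering radius less than $\sqrt2$, then $Y=M$. It therefore suffices to prove $M\cong M_n$.

Put $q=\operatorname{covol}M/|\operatorname{Aut}M|$. Since $F$ preserves orientation, $\mu\le|W(E_8)^+|/q$. By Lemma 4, every majorant satisfies
$$Kq\le\theta:=m\,\omega_n\,|W(E_8)^+|.\tag{8}$$

**Step 1: a majorant.** Put
$$a=\operatorname{dist}(x,E_8)^2,\qquad b=\operatorname{dist}(x,\tfrac12E_8)^2,\qquad s=\operatorname{dist}(y,Y)^2 .$$
The diagram $\widetilde E_8$ has only one node of mark 1. By (3) and Lemma 6, a vector of level $c<3$ has just one nonzero $t_i$, and its mark is at most 2. So its centre projects into $\frac12E_8$. No level lies in $(1,2)$, and $\frac23<\frac34\le1-b$. Hence
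$$f=\max(2-a-s,\ 1-b)$$
is a majorant.

Let $\psi(s)$ be the mean of $f$ over $x$. It is convex and non-increasing in $s$. By (F5), $\psi(0)=2-\frac{929}{1620}<1.427$.

Let $\alpha$ be the highest root. On the fundamental alcove, $b\le|x-\frac12\alpha|^2=a-(x,\alpha)+\frac12$. So for $s=\frac12$ we have
$$f\le1-b+\big(1-(x,\alpha)\big).$$
The last bracket is a barycentric coordinate of the alcove, and has mean $\frac19$. Thus $\psi(\frac12)\le1-\frac{929}{6480}+\frac19<0.968$. Consequently
$$\psi(s)\le1.427(1-0.64s)\ \text{ for }s\le\tfrac12,\qquad\psi(s)\le0.968\ \text{ for }s\ge\tfrac12.$$

**Step 2: averaging.** Put $p=m/2$. By Jensen's inequality, $K$ is at least the mean of $\psi(s)^{-p}$ over $y$. The set $\{s<\frac12\}$ is a sphere packing in $U'$, of some density $\Delta$. On it, $(2s)^j$ has mean $d/(d+2j)$. Truncating the binomial series, the mean of $\psi^{-p}$ on this set is at least
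$$K_{\rm in}=1.427^{-p}\sum_{j=0}^5\binom{p+j-1}{j}\,0.32^j\,\frac d{d+2j}.$$
Off this set, $\psi^{-p}\ge K_{\rm out}=0.968^{-p}$. So $K\ge\Delta K_{\rm in}+(1-\Delta)K_{\rm out}$. The density bounds in (F2) give the third row below. The row $q_0$ is used in Step 3.

| $d$ | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $K_{\rm in}>$ | 0.39 | 0.475 | 0.529 | 0.565 |
| $K_{\rm out}>$ | 1.157 | 1.176 | 1.195 | 1.215 |
| $K>$ | 0.39 | 0.54 | 0.70 | 0.79 |
| $q_0$ | $1$ | $1/4$ | $\sqrt2/12$ | $1/144$ |
| $Kq_0>$ | 0.39 | 0.135 | 0.0824 | 0.0054 |
| $\theta<$ | 0.355 | 0.123 | 0.0821 | 0.0051 |

By (8), $q<q_0$.

**Step 3: the lattices with $q<q_0$.** We use (7) and $\operatorname{covol}M\ge\kappa_d$.

- For $d=1$, minimal norm at least 4 gives $q\ge1$. So $M=A_1$.
- For $d=2$, square lattices have $q\ge\frac14$, and lattices with at most 4 automorphisms have $q\ge\sqrt3/4$. Hexagonal lattices of minimal norm at least 4 have $q\ge\sqrt3/6$. So $M=A_2$.
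- For $d=4$, at most 288 automorphisms gives $q\ge\frac1{144}$. Lattices similar to $\mathbb Z^4$ have $q\ge\frac1{96}$. Those similar to $D_4$ with minimal norm at least 4 have $q\ge\frac8{1152}$. So $M=D_4$.
- For $d=3$, at most 16 automorphisms gives $q\ge\frac18$. Hexagonal lattices have 24 automorphisms, and those other than $A_2\oplus A_1$ have $q\ge2\sqrt3/24$. Cubic lattices have 48, and those of minimal norm at least 4 have $q\ge4\sqrt2/48$. The body-centred cubic lattice of minimal norm 2 has a vector of norm $\frac83$, contrary to (7). So $M$ is $A_3$, $A_1^3$ or $A_2\oplus A_1$.

**Step 4: excluding $A_1^3$ and $A_2\oplus A_1$.** Their squared covering radii are $\frac32$ and $\frac76$, so $Y=M$. We claim that
$$f'=\max(2-a-s,\ \tfrac23)$$
is a majorant.

If not, there are a point $P=(z,t)$ with $t^2>f'(z)$ and a vector $v\in\Omega$ with $-(P,v)<-(P,\delta)$. Choose $v$ minimizing $-(P,v)$. By (1) its level satisfies $c<3$, so $\mathcal Wv\subset\Omega$ by Lemma 6.

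The point $P$ lies strictly above every mirror $\sigma_w$. By minimality, the centre $z_1=(x_1,y_1)$ of $v$ lies strictly inside none of these hemispheres. So
$$2\le\operatorname{dist}(z_1,X)^2\le\tfrac52.$$
For a nearest point $w\in X$, (6) gives $|(v,\beta_w)|\le c/4<1$. By (2) this product vanishes, so $a(x_1)+s(y_1)=2$.

Since $x_1\in\frac12E_8$, we have $a(x_1)\in\{0,\frac12,1\}$. The value 0 is too small, and the value 1 is excluded by Lemma 12. So $x_1$ is half a root modulo $E_8$, $M=A_1^3$, and $y_1$ is the centre of a cube.

The 16 nearest points $w\in X$ then give vectors $w-z_1=(\pm1,\pm1,\pm1,\pm1)/\sqrt2$, whose reflections generate $W(D_4)$. The stabilizer of $x_1$ in $\widetilde W$ supplies $W(E_7)$ on the orthogonal complement. So the point group at $v$ contains $W(D_4)^+\times W(E_7)^+$, which has no invariant subspace of dimension 3. But $F$ preserves $U'$. This contradiction proves the claim.

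Let $\psi'(s)$ be the mean of $f'$ over $x$; it is non-increasing and at most $\psi(s)$. The set $\{a<u\}$ has density at most $\pi^4u^4/24$. Integrating in $u$ gives
$$\psi'(s)\le\tfrac23+\tfrac{\pi^4}{120}\big(\tfrac43-s\big)^5\qquad(s\le\tfrac43).$$
Thus $\psi'(0.6)^{-11/2}>2.62$ and $\psi'(0.7)^{-11/2}>4.86$. The set $\{s<u\}$ has density at most $(2u)^{3/2}\Delta$. Therefore the majorant $f'$ has
$$K\ge0.529\,\Delta+1.195(1-\Delta)+1.42(1-1.2^{3/2}\Delta)+2.24(1-1.4^{3/2}\Delta).$$

For $A_1^3$ we have $\Delta<0.524$, $K>1.58$ and $q=\sqrt2/24$. For $A_2\oplus A_1$ we have $\Delta<0.605$, $K>1.07$ and $q=\sqrt6/24$. In both cases $Kq>0.09>\theta$, contrary to (8). ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Let $\Gamma$ preserve orientation, with $\operatorname{vol}\Gamma\le\omega_n$. By Proposition 13, $X=E_8\oplus M_n$. The vectors $\delta$ and $\nu(w)$, $w\in X$, span the lattice
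$$\mathbb Z\delta\oplus\mathbb Z\delta'\oplus X=N_n.$$
The group $\Lambda$ permutes these vectors, and $\mathcal W$ is generated by reflections in norm 2 vectors of $N_n$. So both groups lie in $\Gamma_n$.

In any $\mathcal W^+$-orbit in $\Omega$, choose $v$ minimizing $-(v,\delta)$. A reflection of $\mathcal W$ fixes $\delta$, so $v$ also minimizes this quantity on $\mathcal Wv$.

Suppose $v=c\nu(z)\ne\delta$. Since $-(\sigma_wv,\delta)=\frac12c|z-w|^2$, we get $\operatorname{dist}(z,X)^2\ge2$. Both $E_8$ and $M_n$ have covering radius at most 1. So both components of $z$ are at distance exactly 1 from their lattices, contrary to Lemma 12.

Hence $\Omega=\mathcal W^+\delta$, and $\Gamma=\mathcal W^+\Lambda\subset\Gamma_n^+$. The group $\Gamma_n^+$ is a non-uniform arithmetic lattice, so $\operatorname{vol}\Gamma_n^+\ge\omega_n$ by Theorem A. Therefore $\Gamma=\Gamma_n^+$ and $\operatorname{vol}\Gamma=\omega_n$. A lattice of this covolume exists by Theorem A, so part 1 follows.

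Part 1 applied to $\Gamma^+$ gives the inequality in part 2. The group $\Gamma_n$ attains it, because it contains reflections. If $\Gamma$ attains it, we may assume $\Gamma^+=\Gamma_n^+$. The normalizer of $\Gamma_n^+$ is a non-uniform lattice containing both $\Gamma$ and $\Gamma_n$. By the inequality it equals both. ∎

*Proof of Corollary 2.* By Theorem 1 and passage to the orientation cover, it suffices to exclude an orientation-preserving non-uniform lattice with $n\le16$ and covolume at most $\omega_{17}$. Apply Lemma 3 and (F3) at an arbitrary cusp.

For $n\le14$ we get $\mu>6\cdot10^{15}$. But $\mu\le|H|/\rho_m\le|B_{13}|/0.15<4\cdot10^{14}$.

For $n=15$ we get $\mu>5.4\cdot10^{15}$ and $2|H|>10^{15}$. So $H=F=B_{14}^+$, and (4) gives $\mu<1.5\cdot10^{15}$, a contradiction.

For $n=16$ we get $\mu>4.8\cdot10^{15}$ and $2|H|>5.3\cdot10^{14}$. Then $G$ is $B_{15}$ with $I\le80$, or $B_{13}\times\operatorname{Aut}A_2$ with $I=1$, or $W(E_8)\times W(E_7)$ with $I\le3$.

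As in Proposition 8, $F$ has a normal subgroup $W(R)^+$ with $R=D_{15},D_{14},D_{13}$ or $E_8$. Inequality (4) leaves only $R=D_{15}$ with $\ell^{15}<9$, and the argument of case (b) gives $H\supset W(R)^+$. So every cusp has type (I) with $R=D_{15}$. The first two paragraphs of the proof of Proposition 9 give $\ell=1$. The proof of Proposition 11 now produces a cusp not of this type, a contradiction.

The stated volume is $\omega_{17}/2$. ∎
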